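\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Exa}[Thm]{Example}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\D{\mathcal D}
\def\HH{\mathcal H}
\def\WW{\mathcal W}
\def\Om{\Omega}
\def\eps{\varepsilon}
\def\de{\delta}
\def\d{\partial}
\def\db{\bar\partial}
\def\Re{\operatorname{Re}}
\def\dom{\operatorname{dom}}

\begin{document}

\title[Global regularity without exact regularity]{Global regularity without exact regularity in the $\bar\partial$-Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$ and $s_0>0$, we construct a smoothly bounded pseudoconvex domain in $\C^n$ whose Bergman projection and $\db$-Neumann operator preserve smoothness up to the boundary, but preserve no Sobolev space $W^s$ with $s\ge s_0$. Thus {\em global regularity does not imply exact regularity}.

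The same construction exhibits every smoothly bounded pseudoconvex domain as a hyperplane section of one with {\em compact} $\db$-Neumann operator. It follows that compactness implies neither the existence of a Stein neighborhood basis nor Diederich--Forn\ae ss index one, and that it is not preserved by transversal intersections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview for non-specialists}
A boundary value problem is {\em globally regular} if data that are smooth up to the boundary have solutions that are smooth up to the boundary. It is {\em exactly regular} if the solution operator preserves every $L^2$ Sobolev space $W^s$, $s\ge0$. The second property implies the first by the Sobolev lemma.

For the $\db$-Neumann problem on smoothly bounded pseudoconvex domains, the converse is a long-standing question; see the discussions by Boas and Straube \cite{BS99} and by Straube \cite[Chapter 5]{St10}. For the Bergman projection, it asks whether Condition R of Bell and Ligocka \cite{BL80} always comes with estimates that lose no derivatives.

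We show that the answer is negative in every dimension $n\ge3$. At most small scales, our domains satisfy the estimates of a domain with compact solution operator. Along a sparse sequence of scales, they behave like a worm domain. The dimension $n=2$ is not decided here.

\subsection{Known results on global regularity}
The following is the background for the question.
\begin{enumerate}
\item Compactness of the $\db$-Neumann operator implies exact regularity, by Kohn and Nirenberg \cite{KN65}. This covers Catlin's Property (P), and hence the domains of finite type \cite{C84}.
\item Plurisubharmonic defining functions and the vector field method give exact regularity, by Boas and Straube \cite{BS91,BS99}. So do the more general conditions of Straube \cite{St08} and Harrington \cite{Ha11}.
\item Diederich--Forn\ae ss index one gives exact regularity when the Levi eigenvalues are comparable, by Liu and Straube \cite{LS22}.
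\item On the worm domains of Diederich and Forn\ae ss \cite{DF77b}, exact regularity fails by Barrett \cite{Ba92}, following Kiselman \cite{Ki91}. See Barrett and \c Sahuto\u glu \cite{BaS12} for higher dimensions.
\item Global regularity also fails on the worm domains, by Christ \cite{Ch96}. His proof shows that on these domains it would imply exact regularity.
\end{enumerate}
In all these results, the two kinds of regularity hold or fail together.

\subsection{Known results on compactness}
Sibony \cite{Si87} proved that Property (P) implies both the existence of a Stein neighborhood basis and Diederich--Forn\ae ss index one. This leads to the question whether compactness, or even global regularity, has the same consequences; compare \cite{Sa06,LS22}. Property (P) also passes to intersections. Ayy\"ur\"u and Straube \cite{AS15} considered the corresponding problem for compactness, and solved it positively for $(0,n-1)$-forms on transversal intersections.

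The closest earlier work is by Wang, Yuan and Zhang \cite{WYZ26}. They found a smooth pseudoconvex complete Reinhardt domain in $\C^3$ with compact $\db$-Neumann operator and an analytic disc in the boundary. The discovery that such a disc can coexist with compactness is theirs. Theorem~\ref{compact} below replaces the disc by the boundary of an arbitrary smooth pseudoconvex domain, and answers the three questions just mentioned in the negative for $n\ge3$.

\subsection{Transversal derivatives of the Levi form}
Our construction has a point of resemblance with Zaitsev's quartic tensor \cite{Z17}. There one extends a vector in the Levi kernel to a vector field that is Levi-orthogonal to the nondegenerate directions. One then differentiates its Levi form twice, also in directions {\em outside the Levi kernel}. On a pseudoconvex hypersurface, this detects invariant positivity that the Levi form at the point does not see.

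For a Hartogs domain, such a transversal component of the tensor plays the role of the parameter $A$ in Kohn's weight $e^{-A|z|^2}$ on the base (Example~\ref{tensor}). Kohn \cite{K73} showed that this weight gives $W^s$ estimates once $A$ is large in terms of $s$. We make the boundary infinitely flat in the fiber directions. Then $A$ is no longer fixed by a finite jet, and can be prescribed as a slowly varying {\em function of the scale}, which we call the profile. The profile gives a similar positivity in quantitative form (Lemma~\ref{lift}), and the proofs do not depend on the theorems of \cite{Z17}.

\subsection{More details on the proofs}
In \S\ref{hartogs} we construct the domains and show that the profile appears as a weight in the basic estimate. The link between Hartogs domains and weights on the base is the Forelli--Rudin construction; see \cite{Li89}.

In \S\ref{regular} we prove a criterion valid on every smoothly bounded pseudoconvex domain: a compactness estimate on a set of scales of density one implies regularity with an arbitrarily small loss. The passage from boundary layers to frequency bands goes back to Catlin \cite{C87}.

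In \S\ref{irregular} we adapt Barrett's scaling argument \cite{Ba92} to the scales where the profile vanishes. The critical exponent found there is his. The applications to compactness are in \S\ref{appl}, where the test for noncompactness follows Fu and Straube \cite{FS98}.

\section{Notation and main results}

Smooth means $C^\infty$. For a bounded pseudoconvex domain $\Om\subset\C^n$, we write $\de$ for the distance to the boundary, $\|\cdot\|_s$ for the norm of $W^s(\Om)$, and $\|\cdot\|=\|\cdot\|_0$. The complex Hessian of a function $b$ is
$$\HH_b(v)=\sum b_{z_j\bar z_k}v_j\bar v_k .$$
For $1\le q\le n$, let $\dom_q$ be the space of $(0,q)$-forms in $\dom\db\cap\dom\db^*$, and put
$$\D u=(\db u,\db^*u).$$
The $\db$-Neumann operator $N_q$ sends $f\in L^2$ to the unique $u\in\dom_q$ with
\begin{equation}\label{weak}
(\D u,\D v)=(f,v),\qquad v\in\dom_q .
\end{equation}
The Bergman projection on functions satisfies Kohn's formula $P=I-\db^*N_1\db$.

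When the boundary is smooth, we use the following facts from \cite[Chapter 2]{St10}. A form smooth on $\overline\Om$ lies in $\dom_q$ if and only if its normal part vanishes on $\d\Om$, and such forms are dense in the graph norm. They satisfy
\begin{equation}\label{basic}
\|u\|^2+\sum_{J,k}\|\d u_J/\d\bar z_k\|^2\lesssim\|\D u\|^2 .
\end{equation}
If $b\in C^2(\overline\Om)$ is nonpositive, and $\HH_b(v)\ge\ell|v|^2$ on the support of $u$ for a function $\ell\ge0$, then
\begin{equation}\label{twist}
\int_\Om e^b\ell\,|u|^2\le\|\D u\|^2 .
\end{equation}

Our main result is the following.

\begin{Thm}\label{main}
For every $n\ge3$ and $s_0>0$, there is a smoothly bounded pseudoconvex domain $\Om\subset\C^n$ such that:
\begin{enumerate}
\item The operators $P,N_1,\dots,N_n$ are continuous from $W^{s+\eps}$ to $W^s$ for all $s\ge0$ and $\eps>0$. In particular, they preserve smoothness on $\overline\Om$.
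\item For every $s\ge s_0$, neither $P$ nor $N_1$ maps $W^s$ into itself.
\end{enumerate}
\end{Thm}

The domain is explicit:
$$
\Om=\bigl\{(z,\zeta)\in D\times\C^{n-2}:\ \log|\zeta|^2+\sqrt t+t^{1/4}\sin^2(t^{1/8})\,|z|^2<0\bigr\}.
$$
Here $D\subset\C^2$ is a worm domain, and $t=-\log(-\rho(z))$ for a suitable defining function $\rho$ of $D$.

Dropping the sine factor leads to the second result. Recall that the {\em Diederich--Forn\ae ss index} is the supremum of all $\eta\in(0,1)$ such that $-(-r)^\eta$ is plurisubharmonic in the domain for some smooth defining function $r$.

\begin{Thm}\label{compact}
Let $D\subset\C^d$ be a smoothly bounded pseudoconvex domain and let $n>d$. Then $D$ is the transversal section by $\C^d\times\{0\}$ of a smoothly bounded pseudoconvex domain in $\C^n$ on which $N_1,\dots,N_n$ are compact.

In addition, the following hold for every $n\ge3$.
\begin{enumerate}
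\item[(i)] For every $\eps>0$, there is a smoothly bounded pseudoconvex domain in $\C^n$ with all $N_q$ compact, hence exactly regular, whose Diederich--Forn\ae ss index is less than $\eps$ and whose closure has no Stein neighborhood basis.
\item[(ii)] There are two smoothly bounded pseudoconvex domains in $\C^n$ with all $N_q$ compact, with transversal boundaries and connected intersection, such that $N_q$ of the intersection is noncompact for every $1\le q\le n-2$.
\end{enumerate}
\end{Thm}

By \cite{AS15}, the range of $q$ in (ii) is optimal. Parts (1) and (2) of Theorem~\ref{main} are proved in \S\ref{regular} and \S\ref{irregular} respectively, and Theorem~\ref{compact} in \S\ref{appl}. The following example illustrates the construction.

\begin{Exa}\label{tensor}
For a constant $A\ge0$, consider the hypersurface
$$2\Re w=|\zeta|^2e^{A|z|^2}$$
in $\C^3$. Its Levi kernel at $0$ is spanned by $\d_z$. Describe $(1,0)$ vector fields by their $(z,\zeta)$-components. The field $\d_z-A\bar z\zeta\d_\zeta$ is Levi-orthogonal to $\d_\zeta$, and its Levi form is $A|\zeta|^2e^{A|z|^2}$. So the quartic tensor $\tau^4$ and the Levi form $\tau^2$ of \cite{Z17} satisfy
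$$\tau^4_0(\d_\zeta,\d_{\bar\zeta},\d_z,\d_{\bar z})=A\,\tau^2_0(\d_\zeta,\d_{\bar\zeta}).$$
On the pseudoconvex side, the $\zeta$-fiber over $(z,w)$ has area $2\pi(\Re w)e^{-A|z|^2}$. Integration over the fibers thus produces Kohn's weight with the same $A$.
\end{Exa}

\section{Hartogs domains with a prescribed profile}\label{hartogs}

\subsection{Construction of the domains}

\begin{Def}
A {\em profile} is a smooth function $A$ on $[1,\infty)$ with
$$0\le A(t)\le t^{1/4},\qquad A^{(k)}(t)=O(t^{-5/8})\quad\text{for each }k\ge1 .$$
\end{Def}

Both $t^{1/4}$ and $t^{1/4}\sin^2(t^{1/8})$ are profiles.

Fix a profile $A$ and a smoothly bounded pseudoconvex domain $D\Subset\{|z|<R\}\subset\C^d$. By \cite{DF77a}, there are a smooth defining function $\rho_1$ and $\eta_1>0$ such that $-(-\rho_1)^{\eta_1}$ is plurisubharmonic on $D$. For $t_1=-\log(-\rho_1)$, this says that $\HH_{t_1}(v)\ge\eta_1|\d t_1(v)|^2$. Put
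$$\rho=c\,e^{-|z|^2}\rho_1,\qquad t=-\log(-\rho)=t_1+|z|^2-\log c .$$
Then, with $\eta>0$ independent of the constant $c>0$,
\begin{equation}\label{df}
\HH_t(v)\ge\eta\bigl(|\d t(v)|^2+|v|^2\bigr).
\end{equation}
Taking $c$ small, we have $t\ge T$ on $D$, where $T\ge1$ is as large as we wish. Define
$$\Psi(t,z)=\sqrt t+A(t)|z|^2,\qquad \psi(z)=\Psi(t(z),z).$$
For large $T$,
\begin{equation}\label{slope}
\tfrac14t^{-1/2}\le\Psi_t\le t^{-1/2}\le1,\qquad t\ge T,\quad |z|\le R .
\end{equation}

\begin{Lem}\label{psi}
If $T$ is large, then on $D$, with $a=A(t)+t^{-1/2}$,
$$a|v|^2\lesssim\HH_\psi(v),\qquad |\d\psi(v)|^2\lesssim t\,\HH_\psi(v).$$
\end{Lem}

\begin{proof}
We have
$$
\HH_\psi(v)=\Psi_t\HH_t(v)+A|v|^2+\Psi_{tt}|\d t(v)|^2+2A'\Re\Bigl(\d t(v)\sum z_j\bar v_j\Bigr).
$$
The last two terms are $O(t^{-5/8})(|\d t(v)|^2+|v|^2)$. By \eqref{df} and \eqref{slope}, for large $T$,
$$\HH_\psi(v)\ge\tfrac\eta8\,t^{-1/2}\bigl(|\d t(v)|^2+|v|^2\bigr)+A|v|^2 .$$
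This gives the first claim. The second follows from
$|\d\psi(v)|\le t^{-1/2}|\d t(v)|+Rt^{1/4}|v|$.
\end{proof}

We fix such a $T$. For $m\ge1$, the {\em domain over $D$ with profile $A$} is
\begin{equation}\label{Om}
\Om=\{(z,\zeta)\in D\times\C^m: h<1\},\qquad h=|\zeta|^2e^{\psi(z)} .
\end{equation}
It is bounded and connected. Since $\psi\to\infty$ at $\d D$, its boundary is the union of $\{h=1\}$ and $\d D\times\{0\}$.

\subsection{The Hessian along Levi-orthogonal lifts}
For $(v,w)\in\C^d\times\C^m$, a direct calculation gives
\begin{equation}\label{schur}
\HH_h(v,w)=e^\psi|w+\d\psi(v)\zeta|^2+h\,\HH_\psi(v).
\end{equation}
Thus $h$ is plurisubharmonic, and $(v,-\d\psi(v)\zeta)$ is the lift of $v$ orthogonal to the fibers. As in Example~\ref{tensor}, the Hessian along this lift vanishes to second order at $\zeta=0$, and the coefficient contains the profile.

\begin{Lem}\label{lift}
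On the set $\{1/4\le h\le1\}$ we have $\HH_h(v,w)\gtrsim a\,(|v|^2+|w|^2)$.
\end{Lem}

\begin{proof}
The bound for $a|v|^2$ follows from \eqref{schur} and Lemma~\ref{psi}. Since $|\zeta|^2\le e^{-\psi}$, the same lemma gives
$$a|w|^2\lesssim a\,|w+\d\psi(v)\zeta|^2+a\,t\,e^{-\psi}\,\HH_\psi(v).$$
As $a\le2t^{1/4}$ and $\psi\ge\sqrt t$, the function $a\,t\,e^{-\psi}$ is bounded. Now apply \eqref{schur} again.
\end{proof}

\subsection{Smoothness of the boundary}

\begin{Lem}\label{smooth}
The domain $\Om$ is smoothly bounded and pseudoconvex. Near $\d D\times\{0\}$ it has a defining function $\rho(z)+\varphi(z,\zeta)$, where $\varphi$ vanishes to infinite order on $\{\zeta=0\}$. Moreover, on $\Om$,
\begin{equation}\label{dist}
e^{-t}(1-h)\lesssim\de\lesssim e^{-t}.
\end{equation}
\end{Lem}

\begin{proof}
The part $\{h=1\}$ of the boundary is smooth, and strictly pseudoconvex by Lemma~\ref{lift}.

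For $|z|<R$ and large $\sigma$, define $\Gamma(\sigma,z)\ge T$ by $\Psi(\Gamma,z)=\sigma$. By \eqref{slope}, the function $\Gamma$ is smooth and comparable to $\sigma^2$. Implicit differentiation shows that each of its derivatives is bounded by a power of $\sigma$. Put
$$\varphi(z,\zeta)=e^{-\Gamma(\sigma,z)},\qquad\sigma=-\log|\zeta|^2 .$$
Each derivative of $\varphi$ is $O(e^{C\sigma-c\sigma^2})$ for some $C,c>0$. Hence $\varphi$ extends smoothly across $\zeta=0$ and vanishes there to infinite order.

For small $\zeta\ne0$, the condition $h<1$ means $t<\Gamma$, that is, $\rho+\varphi<0$. Since $d(\rho+\varphi)=d\rho\ne0$ on $\d D\times\{0\}$, the boundary is smooth there. It is pseudoconvex because its strictly pseudoconvex points are dense.

The upper bound in \eqref{dist} holds because $\Om\subset D\times\C^m$. Near $\d D\times\{0\}$, the distance $\de$ is comparable to
$$-(\rho+\varphi)=e^{-t}\bigl(1-e^{-(\Gamma-t)}\bigr),$$
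and \eqref{slope} gives $\Gamma-t\ge\sigma-\psi=-\log h\ge1-h$. This proves the lower bound there. On the rest of $\Om$, the function $t$ is bounded and $\de$ is comparable to $1-h$.
\end{proof}

\subsection{The profile as a weight in the basic estimate}

\begin{Pro}\label{weight}
On the domain \eqref{Om}, for all $q\ge1$ and $u\in\dom_q$,
$$\int_{\{\de<1/e\}}A\bigl(\log(1/\de)\bigr)\,|u|^2\lesssim\|\D u\|^2 .$$
\end{Pro}

\begin{proof}
By density and Fatou's lemma, we may assume that $u$ is smooth on $\overline\Om$.

{\em Step 1: the outer part of the fibers.} Let $b=-(1-h)^{1/2}$, and let $\ell$ be the smallest eigenvalue of $\HH_b$. Then $-1\le b<0$ and $\HH_b\ge\frac12(1-h)^{-1/2}\HH_h$. We claim that
$$\int_\Om\ell|u|^2\lesssim\|\D u\|^2,$$
although $b$ is smooth only in the interior. By a fixed partition of unity and \eqref{basic}, it suffices to treat $u$ supported in a compact set $K\subset\overline\Om$ such that $K+\eps\nu\subset\Om$ for a fixed vector $\nu$ and all small $\eps>0$. Apply \eqref{twist} to $b(\cdot+\eps\nu)$, multiplied by a cutoff function equal to $1$ near $K$. Letting $\eps\to0$ and using Fatou's lemma proves the claim. With Lemma~\ref{lift}, we obtain
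\begin{equation}\label{outer}
\int_{\{h\ge1/4\}}a\,(1-h)^{-1/2}|u|^2\lesssim\|\D u\|^2 .
\end{equation}

{\em Step 2: the inner part of the fibers.} A smooth function $f$ on the ball $\{|\zeta|\le r\}$ satisfies
$$\int_{|\zeta|<r/2}|f|^2\lesssim\int_{r/2<|\zeta|<r}|f|^2+r^2\int_{|\zeta|<r}|\db f|^2,$$
uniformly in $r$. To see this, multiply $f$ by a cutoff function, apply the Poincar\'e inequality, and use that $\|\nabla g\|$ is a constant multiple of $\|\db g\|$ for compactly supported $g$.

Apply this to the coefficients of $u$ on each fiber, where $r^2=e^{-\psi(z)}$. Multiply by $a$, which depends only on $z$, and integrate over $D$. Since $ae^{-\psi}$ is bounded, \eqref{basic} and \eqref{outer} yield
\begin{equation}\label{all}
\int_\Om a\,(1-h)^{-1/2}|u|^2\lesssim\|\D u\|^2 .
\end{equation}

{\em Step 3: comparison of the weights.} Consider a point where $l=\log(1/\de)$ is large. By \eqref{dist}, we have $t\le l+C$ and $1-h\lesssim e^{t-l}$. If $t\le l-\sqrt l$, then
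$$a(1-h)^{-1/2}\gtrsim l^{-1/2}e^{\sqrt l/2}\gtrsim A(l).$$
Otherwise $|t-l|\le\sqrt l$, and the bound on $A'$ gives $A(l)\le A(t)+1$. In both cases $A(l)\lesssim1+a(1-h)^{-1/2}$. This inequality is trivial for bounded $l$, so \eqref{all} and \eqref{basic} finish the proof.
\end{proof}

\section{Regularity from compactness at most scales}\label{regular}

\subsection{A criterion for global regularity}
Let $\Om$ now be any smoothly bounded pseudoconvex domain, and fix $q\ge1$. For integers $k$, let $\gamma_k$ be the smallest constant such that
$$\int_{\{e^{-k-1}<\de\le e^{-k}\}}|u|^2\le\gamma_k\|\D u\|^2,\qquad u\in\dom_q .$$

\begin{Thm}\label{crit}
Assume that for every $\eps>0$, the set $\{k\ge1:\gamma_k>\eps\}$ has density zero. Then $N_q$ is continuous from $W^{s+\eps}$ to $W^s$ for all $s\ge0$ and $\eps>0$. If $q=1$, the same holds for $P$.
\end{Thm}

The proof occupies the next three subsections.

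\subsection{Tangential frequency cutoffs}
Identify a collar of $M=\d\Om$ in $\overline\Om$ with $M\times[0,y_0)$ along the normal lines, so that $y=\de$. Multiply the coefficients of all forms by the square root of the Jacobian. The $L^2$ norm then becomes that of the product measure, and
$$\D=S\d_y+Y .$$
Here $Y$ is a first order differential operator on $M$, depending smoothly on $y$. It acts from the bundle $V=\Lambda^{0,q}|_M$ to $V'=(\Lambda^{0,q+1}\oplus\Lambda^{0,q-1})|_M$. The bundle map $S\colon V\to V'$ is the symbol of $\D$ at $d\de$. It is independent of $y$, and is a constant multiple of an isometric embedding.

Choose a unitary connection on $V$ that preserves the splitting into normal and tangential parts. Transport it to $SV$, and add any unitary connection on $(SV)^\perp$ to obtain one on $V'$. On both bundles put
$$\Lambda=(1+\nabla^*\nabla)^{1/2}.$$
Functions of $\Lambda$ act for each fixed $y$. They commute with $S\d_y$ and preserve the boundary condition. We write $\Pi_I$ for the spectral projection of $\log\Lambda$ on an interval $I$.

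\begin{Lem}\label{comm}
Let $\beta\colon\R\to[0,1]$ be smooth, with $\beta'$ supported in $[c_1,c_2]$. For $k\ge1$, put
$$B=\beta(\log\Lambda-k),\qquad\Pi=\Pi_{[k+c_1-1,\,k+c_2+1]} .$$
Then, in the $L^2$ operator norm and for every $N$,
$$[Y,B]=O(1),\qquad [Y,B]-\Pi[Y,B]\Pi=O(e^{-Nk}).$$
If $u\in\dom_q$ is supported in $\{y\le y_0/2\}$, then $Bu\in\dom_q$ and $\D Bu=B\D u+[Y,B]u$.
\end{Lem}

\begin{proof}
Let $\hbar=e^{-k}$. Up to an additive constant, $B$ is a compactly supported smooth function of $\hbar^2\Lambda^2$. We use the semiclassical functional calculus \cite[Chapter 14]{Zw12}, which applies equally to bundles because the principal symbol of $\Lambda^2$ is scalar. It shows that $B$ is a semiclassical pseudodifferential operator with the same scalar principal symbol $\beta(\log|\xi|)$ on $V$ and $V'$. Outside the set $\{c_1\le\log|\xi|\le c_2\}$, its full symbol is a locally constant scalar.

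Hence $[Y,B]=\hbar^{-1}[\hbar Y,B]$ is uniformly bounded and microlocally supported in that set. Take $\tilde\beta$ supported in $(c_1-1,c_2+1)$ and equal to $1$ near $[c_1,c_2]$, and put $\tilde B=\tilde\beta(\log\Lambda-k)$. Then
$$[Y,B]=\tilde B[Y,B]\tilde B+O(\hbar^N).$$
Since $\tilde B=\Pi\tilde B=\tilde B\Pi$, the second estimate follows. The last assertion is clear for smooth $u$, and follows in general by density.
\end{proof}

\subsection{From boundary layers to frequency bands}

\begin{Lem}\label{band}
Let $v\in\dom_q$ be supported in $\{y\le y_0/2\}$ and satisfy $v=\Pi_{[k-2,k+3]}v$. Then, with a constant independent of the integers $k,L\ge1$,
$$\|v\|^2\lesssim\gamma_{k,L}\|\D v\|^2,\qquad\gamma_{k,L}:=e^{-L}+\sum_{|i-k|\le L}\gamma_i .$$
\end{Lem}

\begin{proof}
We have $\|Yv\|\lesssim e^k\|v\|$, so $\|\d_yv\|\lesssim e^k\|\D v\|$ by \eqref{basic}. In particular $v\in W^1$, and
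$$\sup_y\|v(\cdot,y)\|^2_{L^2(M)}\le2\|v\|\,\|\d_yv\|\lesssim e^k\|\D v\|^2 .$$
So the region $y\le e^{-k-L}$ contributes $O(e^{-L})\|\D v\|^2$ to $\|v\|^2$.

The form $yv$ lies in $W^1_0$, so integration by parts gives $\|yv\|_1\lesssim\|\D(yv)\|$. Therefore
$$e^k\|yv\|\lesssim\|\Lambda(yv)\|\lesssim\|\D(yv)\|\lesssim\|\D v\| .$$
So the region $y\ge e^{-k+L}$ contributes $O(e^{-2L})\|\D v\|^2$. On the remaining region we use the definition of the $\gamma_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{crit}}
Fix an integer $s\ge2$, let $f\in W^s$, and put $u=N_qf$. We first show that $u\in W^{s-1}$.

By interior ellipticity, $u\in W^{s+2}_{\rm loc}(\Om)$. Multiplying $u$ by a cutoff function equal to $1$ near $M$ changes $f$ by a compactly supported form in $W^s$. So we may assume that $u$ and $f$ are supported in $\{y\le y_0/2\}$. Put
$$E_k=\|\Pi_{[k,\infty)}u\|+\|\Pi_{[k,\infty)}\D u\|,\qquad d_k=\|\Pi_{[k-1,k+2]}u\| .$$
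The sequence $E_k$ is bounded and nonincreasing, and $d_k\le E_{k-1}$. The constants below may depend on $f$ and $s$, but not on $k$.

{\em Step 1: an inequality at every scale.} Take $B$ as in Lemma~\ref{comm}, with $\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1,\infty)$. Testing \eqref{weak} with $B^2u$ gives
$$\|\D Bu\|^2=(Bf,Bu)+([Y,B]u,\D Bu)-(\D u,[Y,B]Bu).$$
We have $\|Bf\|\lesssim e^{-sk}$ and $\|Bu\|\lesssim\|\D Bu\|$. By Lemma~\ref{comm},
$$\|[Y,B]u\|\lesssim d_k+e^{-2sk},\qquad|(\D u,[Y,B]Bu)|\lesssim E_{k-1}d_k+e^{-2sk}.$$
Hence $\|\D Bu\|^2\lesssim d_kE_{k-1}+e^{-2sk}$. Since $E_{k+1}\le\|Bu\|+\|\D Bu\|+\|[Y,B]u\|$, we obtain
\begin{equation}\label{step1}
E_{k+1}^2\lesssim d_kE_{k-1}+e^{-2sk}.
\end{equation}

{\em Step 2: a gain at most scales.} Now take $\beta$ supported in $[-2,3]$ and equal to $1$ on $[-1,2]$, and put $v=\beta(\log\Lambda-k)u$. Then $d_k\le\|v\|$, and Lemma~\ref{comm} gives $\|\D v\|\lesssim E_{k-3}+e^{-2sk}$. By Lemma~\ref{band} and \eqref{step1},
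$$E_{k+1}^2\le C_0\,\gamma_{k,L}^{1/2}\,E_{k-3}^2+C_Le^{-2sk},$$
where $C_0$ is independent of $L$.

Let $0<\eps<1/2$. By the hypothesis, for a sufficiently large fixed $L$, the integers $k$ with $C_0\gamma_{k,L}^{1/2}\le\eps^2$ have density one. Call them {\em good}. For good $k$,
\begin{equation}\label{gain}
E_{k+1}\le\eps E_{k-3}+Ce^{-sk}.
\end{equation}

{\em Step 3: iteration.} Put $\theta=1/(2s)$, and choose $\eps$ with $\eps^{\theta/5}\le e^{-s}$. For every large integer $K$, the interval $[(1-\theta)K,K-1]$ contains at least $\theta K/5$ good integers at mutual distances at least $4$. Apply \eqref{gain} at each of them, and use the monotonicity of $E_k$ in between. This gives
$$E_K\lesssim\eps^{\theta K/5}+e^{-s(1-\theta)K}\lesssim e^{-(s-1/2)K}.$$
Consequently $\Lambda^{s-1}u\in L^2$. Thus all tangential derivatives of $u$ of order at most $s-1$ are in $L^2$. The coefficients of $u$ satisfy $\Delta u=-4f$, and the boundary is noncharacteristic for $\Delta$. Hence $u\in W^{s-1}$, by partial hypoellipticity \cite[Theorem B.2.9]{H85}.

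{\em Step 4: interpolation.} By the closed graph theorem, $N_q\colon W^k\to W^{k-1}$ is continuous for every integer $k\ge2$. If $q=1$, Kohn's formula shows that $P\colon W^k\to W^{k-3}$ is continuous for $k\ge3$. Both operators are bounded on $L^2$. By interpolation, both are continuous from $W^r$ to $W^{r-3r/k}$ for $0\le r\le k$. Since $k$ is arbitrarily large, the theorem follows. \qed

\subsection{Proof of Theorem~\ref{main}, part (1)}\label{part1}
Let $\Om$ be the domain over any $D$ with the profile
\begin{equation}\label{osc}
A(t)=t^{1/4}\sin^2(t^{1/8}).
\end{equation}
As $A'$ is bounded, Proposition~\ref{weight} and \eqref{basic} give $\gamma_k\lesssim(1+A(k))^{-1}$ for every $q$.

Fix $C>0$. If $K\le k\le2K$ and $A(k)\le C$, then $k^{1/8}$ is within $O(K^{-1/8})$ of a multiple of $\pi$. So $k$ is within $O(K^{3/4})$ of one of $O(K^{1/8})$ numbers $(j\pi)^8$. There are only $O(K^{7/8})$ such $k$. Hence Theorem~\ref{crit} applies. \qed

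\section{Failure of exact regularity}\label{irregular}

\subsection{The worm and its model}\label{worm}
Given $s_0>0$, choose $\mu>\pi$ such that
$$\kappa:=\frac\pi{2\mu}<s_0 .$$
Note that $\kappa<1/2$. Let $\chi\ge0$ be a smooth even convex function on $\R$ with zero set $[-\mu,\mu]$. Write $x=\log|z_1|^2$. The worm domain
$$D=\{\rho_0<0\},\qquad\rho_0=|z_2|^2-2\Re(z_2e^{-ix})+\chi(x),$$
is a smoothly bounded pseudoconvex domain in $\C^2$ with defining function $\rho_0$; see \cite{DF77b} and \cite[\S6.4]{CS01}. In this section, $\Om$ is the domain over $D$ with profile \eqref{osc} and $m=n-2$. It satisfies part (1) of Theorem~\ref{main} by \S\ref{part1}.

Consider the model domains
$$\WW_r=\{|x|<r,\ \Re(z_2e^{-ix})>0\},$$
and fix $\mu'>\mu$ with $D\subset\WW_{\mu'}$. On $\WW_{\mu'}$, let $\omega=\xi+i\theta$ be the holomorphic branch of $\log z_2$ with $|\theta-x|<\pi/2$. Put
$$p=z_1^{-1}e^{-(1+\kappa)\omega}.$$
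The next lemma is a dual form of Barrett's obstruction.

\begin{Lem}\label{orth}
Let $s>\kappa$, and let $g$ be holomorphic on $\WW_\mu$ with
$$\int_{\WW_\mu}|g|^2(1+|z_2|^{-2s})<\infty .$$
Then $g\bar p$ is integrable on $\WW_\mu$, and its integral is zero.
\end{Lem}

\begin{proof}
With $\alpha=\arg z_1$, we have $dV=\frac12|z_1z_2|^2\,d\alpha\,d\xi\,d\theta\,dx$. Hence
$$g\bar p\,dV=\tfrac12\,z_1z_2\,g\,e^{-\kappa\omega}\,e^{2i\kappa\theta}\,d\alpha\,d\xi\,d\theta\,dx .$$
Integrability follows from the Cauchy--Schwarz inequality, because $e^{-2\kappa\xi}/(1+e^{-2s\xi})$ is integrable on $\R$.

The function $\Phi=\int_0^{2\pi}z_1z_2\,g\,e^{-\kappa\omega}\,d\alpha$ is holomorphic in $(z_1,\omega)$ and invariant under rotations of $z_1$. For fixed $\omega$, the variable $z_1$ ranges over an annulus. So $\Phi$ is a holomorphic function of $\omega$ alone, defined on the strip $|\theta|<\mu+\pi/2$. It is integrable on every smaller strip. By Cauchy's theorem, $c=\int_\R\Phi(\xi+i\theta)\,d\xi$ is independent of $\theta$. Therefore
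$$
\int_{\WW_\mu}g\bar p=\frac c2\int_{-\mu}^{\mu}\int_{x-\pi/2}^{x+\pi/2}e^{2i\kappa\theta}\,d\theta\,dx=\frac{c\,\sin(\kappa\pi)\sin(2\kappa\mu)}{2\kappa^2}=0 . \qedhere
$$
\end{proof}

\subsection{Scaling at the zeros of the profile}
Let $t_j=(j\pi)^8$ and $\lambda_j=e^{t_j}$, where $j$ is large. Define
$$D_j=\{z:(z_1,z_2/\lambda_j)\in D\}\subset\WW_{\mu'} .$$
Define a weight $w_j$ on $\WW_{\mu'}$ by
$$w_j(z)=\exp\bigl(m\sqrt{t_j}-m\,\psi(z_1,z_2/\lambda_j)\bigr)\quad\text{on }D_j,$$
and by $w_j=0$ elsewhere. Integration over the fibers gives constants $c_j>0$ such that
\begin{equation}\label{fiber}
\int_\Om G(z_1,\lambda_jz_2)\,dV(z,\zeta)=c_j\int_{D_j}G\,w_j\,dV(z)
\end{equation}
whenever either side is defined.

\begin{Lem}\label{limit}
We have $w_j\lesssim(1+|z_2|)^m$ uniformly in $j$. Moreover, $w_j\to1$ locally uniformly on $\WW_\mu$, and $w_j\to0$ pointwise where $|x|>\mu$.
\end{Lem}

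\begin{proof}
The domain $D_j$ is given by $r_j>0$, where
$$r_j=2\Re(z_2e^{-ix})-|z_2|^2/\lambda_j-\lambda_j\chi(x).$$
So it eventually contains each compact subset of $\WW_\mu$, and eventually omits each point with $|x|>\mu$. Since $\rho$ and $\rho_0$ are comparable, we have on $D_j$
$$t(z_1,z_2/\lambda_j)=t_j-\log r_j+O(1).$$
As $A(t_j)=0$, the function $\Psi(t_j,\cdot)$ is the constant $\sqrt{t_j}$. On compact subsets of $\WW_\mu$ we have $t=t_j+O(1)$, and \eqref{slope} gives $w_j\to1$. On all of $D_j$, \eqref{slope} gives
$$\sqrt{t_j}-\psi\le\max(t_j-t,0).$$
Together with $r_j\le2|z_2|$, this proves the uniform bound.
\end{proof}

\subsection{Proof of Theorem~\ref{main}, part (2)}
Suppose that $P$ preserves a Sobolev space of order at least $s_0$. By the closed graph theorem and interpolation with $L^2$, it is bounded on $W^s$ for some $s$ with $\kappa<s<1/2$.

Choose $F\in C_c^\infty(\WW_\mu)$ with $\int F\bar p\ne0$, and put $f_j(z,\zeta)=F(z_1,\lambda_jz_2)$. By \eqref{fiber} and Lemma~\ref{limit}, we have $\|f_j\|^2\lesssim c_j$ and $\|f_j\|_1^2\lesssim\lambda_j^2c_j$. Hence
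$$\|f_j\|_s^2\lesssim\lambda_j^{2s}c_j .$$
The holomorphic function $Pf_j$ is invariant under rotations of $\zeta$, so it is independent of $\zeta$. Write $Pf_j=g_j(z_1,\lambda_jz_2)$, with $g_j$ holomorphic on $D_j$.

Since $s<1/2$, Hardy's inequality $\|\de^{-s}f\|\lesssim\|f\|_s$ holds on $\Om$; see \cite[Chapter 1, \S11]{LM72}. Also $\de\lesssim-\rho_0\le2|z_2|$ by \eqref{dist}. Therefore
$$\int_\Om|Pf_j|^2|\lambda_jz_2|^{-2s}\lesssim\lambda_j^{-2s}\|Pf_j\|_s^2\lesssim c_j .$$
Combining this with $\|Pf_j\|^2\lesssim c_j$ and \eqref{fiber}, we obtain
\begin{equation}\label{unif}
\int_{D_j}|g_j|^2(1+|z_2|^{-2s})\,w_j\lesssim1 .
\end{equation}
After passing to a subsequence, $g_j$ converges locally uniformly on $\WW_\mu$ to a holomorphic function $g$. By Fatou's lemma, $g$ satisfies the hypothesis of Lemma~\ref{orth}.

For $\eps>0$, put $p_\eps=p\,e^{-\eps\omega^2}$. Since $\theta$ is bounded, this holomorphic function on $\WW_{\mu'}$ decays faster than any power of $|z_2|$, both at $0$ and at $\infty$. Thus $p_\eps(z_1,\lambda_jz_2)$ belongs to the Bergman space of $\Om$, and is orthogonal to $f_j-Pf_j$. By \eqref{fiber},
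$$\int_{D_j}(F-g_j)\,\bar p_\eps\,w_j=0 .$$
By Lemma~\ref{limit} and dominated convergence, $p_\eps w_j^{1/2}$ converges in $L^2(\WW_{\mu'})$ to $p_\eps 1_{\WW_\mu}$. By \eqref{unif}, the functions $(F-g_j)w_j^{1/2}$ are bounded in that space, and on $\WW_\mu$ they converge weakly to $F-g$. Hence
$$\int_{\WW_\mu}(F-g)\,\bar p_\eps=0 .$$
Now let $\eps\to0$, noting that $|p_\eps|\lesssim|p|$ for $\eps\le1$. Lemma~\ref{orth} gives $\int F\bar p=\int g\bar p=0$, contrary to the choice of $F$.

This proves the statement for $P$. By the theorem of Boas and Straube \cite{BS90} (see also \cite{BS99}), on a smoothly bounded pseudoconvex domain, continuity of $N_1$ on $W^s$ implies continuity of $P$ on $W^s$. This gives the statement for $N_1$, and completes the proof of Theorem~\ref{main}. \qed

\section{Applications to compactness}\label{appl}

In this section we prove Theorem~\ref{compact}, using the profile $A(t)=t^{1/4}$ throughout.

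\subsection{Arbitrary sections}
Let $\Om$ be the domain over $D$ with $m=n-d$. Its section by $\{\zeta=0\}$ is $D$, and this section is transversal by Lemma~\ref{smooth}.

The unit ball of $\dom_q$ in the graph norm is precompact in $L^2_{\rm loc}(\Om)$, by interior ellipticity and Rellich's lemma. By Proposition~\ref{weight}, its elements satisfy
$$\int_{\{\de<\eps\}}|u|^2\lesssim|\log\eps|^{-1/4}$$
for small $\eps$. Hence $\dom_q$ embeds compactly in $L^2$, which means that $N_q$ is compact. This proves the first assertion of Theorem~\ref{compact}.

\subsection{Relation with Stein neighborhoods and the Diederich--Forn\ae ss index}
Take for $D$ the worm of \S\ref{worm}, and let $m=n-2$. A defining function of $\Om$ restricts to one of $D$, so the index of $\Om$ is at most that of $D$. The latter tends to $0$ as $\mu\to\infty$, by \cite{DF77b}.

Next, following \cite{DF77b}, consider the annuli
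$$\{|x|\le\pi,\ z_2=-c,\ \zeta=0\},\qquad0\le c\le1 .$$
All their boundaries lie in $\overline\Om$, and so does the whole annulus with $c=0$. By the continuity principle, every pseudoconvex neighborhood of $\overline\Om$ contains all of them. In particular, it contains the point $(1,-1,0)\notin\overline\Om$. So $\overline\Om$ has no Stein neighborhood basis, which proves (i).

\subsection{Relation with the intersection problem}
Let $D\subset\C^{n-2}_z\times\C_w$ be a smoothly bounded convex domain that is contained in $\{\Re w<0\}$ and coincides with this half-space near $0$. Let $\Om$ be the domain over $D$ with $m=1$. By Lemma~\ref{smooth}, it is given near $0$ by
$$\Re w+\tilde\varphi(z,w,\zeta)<0,$$
where $\tilde\varphi$ vanishes to infinite order on $\{\zeta=0\}$. In the coordinates $(z,w_1,w_2)$ and for large $r$, put
$$\Om_1=r\Om,\qquad\Om_2=\{(z,w_1,w_2):(z,w_2,w_1)\in\Om\}.$$
All $N_q$ are compact on both domains.

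As $r\to\infty$, the defining function $\Re w_1+r\tilde\varphi(\cdot/r)$ of $\Om_1$ converges smoothly to $\Re w_1$ near $\overline{\Om_2}$. The domain $\Om_2$ is invariant under the reflection $w_1\mapsto-\bar w_1$, so its boundary meets $\{\Re w_1=0\}$ orthogonally. The set $\Om_2\cap\{\Re w_1<0\}$ is a bundle of half-discs over $D$, hence connected. Transversality and the diffeomorphism type of the intersection are stable under small perturbations. So we can fix $r$ such that the boundaries are transversal and $\Om'=\Om_1\cap\Om_2$ is connected.

We now write $w=(w_1,w_2)$. The domain $\Om'$ lies in $\{\Re w_1<0,\ \Re w_2<0\}$. It contains a product $U\times Z$, where $U$ is a small ball about $0$ in $\C^{n-2}$ and, for a small $c>0$,
$$Z=\{|w|<c,\ \Re w_1<-|w|/2,\ \Re w_2<-|w|/2\}.$$
Consider the holomorphic functions
$$f_\eps(w)=\frac{\eps^2}{(w_1-\eps)^2(w_2-\eps)^2}.$$
By scaling, they are bounded in $L^2(\Om')$, and $\|f_\eps\|_{L^2(Z)}$ has a positive limit as $\eps\to0$. They tend to $0$ locally uniformly, hence weakly.

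Let $1\le q\le n-2$, and suppose that $N_q$ is compact on $\Om'$. The forms $\alpha_\eps=f_\eps\,d\bar z_1\wedge\dots\wedge d\bar z_q$ are $\db$-closed. So $v_\eps=\db^*N_q\alpha_\eps$ is smooth in $\Om'$ and satisfies
$$\db v_\eps=\alpha_\eps,\qquad\|v_\eps\|^2=(N_q\alpha_\eps,\alpha_\eps)\to0 .$$
The coefficient of $d\bar z_1\wedge\dots\wedge d\bar z_q$ in $\db v_\eps$ involves only derivatives in $\bar z$. For fixed $w\in Z$, integrate it against a function in $C_c^\infty(U)$ with integral $1$. Integration by parts gives
$$|f_\eps(w)|\lesssim\|v_\eps(\cdot,w)\|_{L^2(U)} .$$
Thus $\|f_\eps\|_{L^2(Z)}\lesssim\|v_\eps\|\to0$, a contradiction. This proves (ii), and completes the proof of Theorem~\ref{compact}. \qed

\end{document}
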